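# The supercritical Lin–Ni–Takagi problem in dimension three is solvable for every small diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb R^3$ be any smooth bounded domain and let $p\ge5$. We prove that the Neumann problem $-\varepsilon^2\Delta u+u=u^p$ has at least $c/\varepsilon$ nonconstant positive solutions for every sufficiently small $\varepsilon$. No resonant values of $\varepsilon$ are excluded, and no symmetry or nondegeneracy of $\Omega$ is assumed.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$ be a smooth bounded domain and consider

$$-\varepsilon^2\Delta u+u=u^p,\quad u>0\ \text{ in }\Omega,\qquad \partial_\nu u=0\ \text{ on }\partial\Omega. \tag{P}$$

The following conjecture goes back to the work of Lin and Ni [LN]; see also [RW]. It is distinct from their uniqueness conjecture for large $\varepsilon$.

> For every $p>1$, problem (P) has a nonconstant solution for all sufficiently small $\varepsilon$.

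**Known results.** The conjecture holds for subcritical $p$ (Lin–Ni–Takagi [LNT]) and for $p=\frac{N+2}{N-2}$ (Adimurthi–Mancini [AM], Wang [Wa]). For supercritical $p$, the best results I know are the following.

- In balls there are radial solutions for all small $\varepsilon$ [LN, BGT].
- For fixed $\varepsilon$ there are existence results when $p$ is sufficiently close to the critical exponent [DMP, RW].
- In an arbitrary domain and for arbitrary $p$, Malchiodi and Montenegro [MM] construct boundary layers for a set of $\varepsilon$ accumulating at $0$.
- Malchiodi [Ma] and Mahmoudi–Malchiodi [MaM] obtain concentration on nondegenerate closed geodesics and minimal submanifolds of $\partial\Omega$. See [DMM] for higher critical exponents.

The constructions in the last two items must omit infinitely many intervals of resonant $\varepsilon$, accumulating at $0$; see [MaM, remarks after Theorem 1.1]. We settle the conjecture in dimension three, the first dimension with supercritical exponents.

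**Theorem 1.** *Let $\Omega\subset\mathbb R^3$ be a bounded $C^\infty$ domain and let $p\ge5$. There are $\varepsilon_0,c,C>0$ such that, for every $\varepsilon\in(0,\varepsilon_0)$, problem (P) has at least $c/\varepsilon$ nonconstant classical solutions with $u\le C$. Each concentrates along an embedded closed curve in $\partial\Omega$ of geodesic curvature $O(\varepsilon)$.*

Together with [LNT], this proves the conjecture for $N=3$ and all $p>1$. Dimensions $N\ge4$ are not treated here.

**Method.** The idea comes from Tellini's high multiplicity theorem for a one-dimensional indefinite Neumann problem [Te, Section 4]. There the autonomous equation has a center whose time map is not constant. One prescribes the number of laps around the center, lets the amplitude adjust to the available length, and continues the resulting solutions through a singular perturbation.

Here "time" is arclength along a closed curve in $\partial\Omega$. The center is the planar ground state, and the orbits around it are Dancer's periodic solutions [Da]. The constructions of [Ma, MaM] stay at the center, where resonance occurs. We make $k\sim1/\varepsilon$ laps at nonzero amplitude, and the resonance disappears.

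Section 2 shows that the time map is not constant, and Section 3 describes the periodic solutions. Section 4 handles degenerate geodesics. Section 5 is a reduction in the spirit of Whitham's averaged Lagrangian, using high order approximations as in [MM]. For subcritical problems, chains of separated spikes along curves were constructed in [AMW, ACW]; such spikes do not exist when $p\ge5$.

**The ground state.** Throughout, $p\ge5$ and $q=p-1$. Let $w$ be the positive radial decaying solution of $-\Delta w+w=w^p$ in $\mathbb R^2$, and let $L=-\Delta+1-pw^q$. We use these classical facts [Kw, We].

- $w$ is decreasing and $w_r/w\to-1$ at infinity.
- $\int w^{p+1}=\frac{p+1}2\int w^2$ and $\int|\nabla w|^2=\frac q2\int w^2$.
- $w$ minimizes $J(u)=(\int|\nabla u|^2)^{q/2}\int u^2\big/\int|u|^{p+1}$.
- $\ker L=\operatorname{span}\{\partial_1w,\partial_2w\}$. Moreover $L$ has exactly one negative eigenvalue $-\lambda$, which is simple, with a radial eigenfunction $\varphi>0$.

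## 2. The first coefficient of the time map

Put $h=pq\,w^{p-2}\varphi^2$. With inverses taken on radial functions, define $\beta$ by

$$8\beta\int\varphi^2=2\int hL^{-1}h+\int h(L+4\lambda)^{-1}h+pq(p-2)\int w^{p-3}\varphi^4. \tag{1}$$

**Proposition 2.** *$\beta>0$ for every $p\ge5$.*

The notation of the proof is local to this section. Set

$$\eta=1/q\le1/4,\qquad s=1+2\eta,\qquad C_0=\int w^{p+1},\qquad \langle G\rangle=C_0^{-1}\int w^{p+1}G.$$

Let $g=\varphi/w$, normalized by $\langle g^2\rangle=1$, and let $R=\langle g^4\rangle$.

### Step 1. Reduction to moments

Let $Q(G,H)=(qC_0)^{-1}\int wG\,L(wH)$ and $Q(G)=Q(G,G)$. Then $Q(G,1)=-\langle G\rangle$. Since $L$ has index one, $Q(G)\ge0$ whenever $\langle G\rangle=0$.

Testing $-\operatorname{div}(w^2\nabla g)=(qw^q-\lambda)w^2g$ with $g^3$ gives

$$Q(g^2)=\tfrac13R-\tfrac43R_1,\qquad R_1=\eta\lambda\langle w^{-q}g^4\rangle.$$

Put $z=-qrw_r/w$ and $\zeta=1-sz/2$. Then $L(w\zeta)=2w^p-(p+1)w$, and integration by parts gives $\langle\zeta\rangle=0$ and $Q(\zeta)=1$. Define

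$$\Gamma=\langle g^2\zeta\rangle-\tfrac12Q(g^2,\zeta)=1-\tfrac s2\langle g^2z\rangle-\eta+\tfrac s2\langle w^{-q}g^2\rangle. \tag{2}$$

Divide (1) by $p^2qC_0$ and estimate the three terms on the right.

- The first is at least $2[-1+2\langle g^2G\rangle-Q(G)]$ for every radial $G$ of mean zero. The choice $G=\frac12(g^2-1)+\Gamma\zeta$ gives $2R-\frac92-\frac12Q(g^2)+2\Gamma^2$.
- Since $L+4\lambda>0$, testing with $wg^2/2$ bounds the second below by $R-\frac14Q(g^2)-R_1$.
- The third equals $(1-2/p)R$.

The terms in $R_1$ cancel in the sum, so it suffices to prove

$$\Big(\frac{15}4-\frac2p\Big)R-\frac92+2\Gamma^2>0. \tag{3}$$

### Step 2. Pointwise bounds

Put

$$m=w(0)^{-q}<1,\qquad \mu_*=\frac m{1-m},\qquad V=mw^q=e^{-x}.$$

After multiplying the radial variable by $\sqrt{q/m}$, the function $x(r)$ solves

$$x_{rr}+x_r/r=\eta x_r^2+V-m.$$

We use $x\in[0,\infty)$ as independent variable, and primes denote $d/dx$. Let $F=x_r^2$, $\rho=x_r/r$ and $\sigma=-\rho'/\rho$. Then $z=rx_r=F/\rho$ and $z'=2-\sigma z$. Direct calculation gives

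$$\sigma F=\rho-\tfrac12F',\qquad F'=V-m+(\eta-\sigma)F,\qquad 2\rho=V-m+(\eta+\sigma)F, \tag{4}$$

$$F\sigma'=V-(\eta+2\sigma)(V-m)-\eta(\eta+\sigma)F=V-2\sigma(V-m)-2\eta\rho. \tag{5}$$

In particular $\rho(0)=(1-m)/2$ and $\sigma(0)=(1+\mu_*-\eta)/2>\eta$.

In the original variable, the energy $\frac12w_r^2-\frac12w^2+\frac1{p+1}w^{p+1}$ decreases to zero. Hence $w_r^2-w^2+w^{p+1}>0$, which says that $z$ increases. Since $z\to\infty$, we have $\sigma<2/z\to0$. We claim that

$$F'\le(1-m)V,\qquad \mu_*\le2\eta^2,\qquad 0\le\sigma\le\tfrac12-\tfrac\eta5. \tag{6}$$

First, $\sigma>\eta$ as long as $z\le2$. At a first point where $\sigma=\eta$, the bound $F\le2\rho$ and (4) would give $F\le2V$. Then (5) would give $F\sigma'>(1-3\eta-4\eta^2)V\ge0$, which is impossible. Consequently

$$D:=(1-m)V-F'=m(1-V)+(\sigma-\eta)F$$

is positive where $0<z\le2$. From $F''=2\eta F'-2V+2\sigma\rho$ we find that, at any zero of $D$,

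$$\frac{D'}V=2-(1-m)s-\frac2{r^2V}+\frac{1-m}z.$$

The right side is strictly decreasing where $z\ge2$. So $\{D<0\}$ has no bounded component. On an unbounded component $F$ would increase to its limit $m/\eta$. This would give $0<F'/2=\eta F-m+V-\rho\le V-\rho$, which is false for large $r$. Thus $D\ge0$, and so $F\le(1-m)(1-V)$.

Next, in the original variable $|\nabla w|^2=\eta Fw^2/m\le\eta w^2/\mu_*$. Integrating gives $\mu_*\le2\eta^2$. In particular $1-m\ge8/9$ and $\sigma(0)\le\frac12-\frac\eta4$.

Finally, let $\bar\sigma>\sigma(0)$ and suppose that $\{\sigma>\bar\sigma\}$ has a component $(x_1,x_2)$, necessarily bounded. By (5), the function $H=V-2\bar\sigma(V-m)-2\eta\rho$ satisfies $H(x_1)\ge0\ge H(x_2)$. On this component

$$H'>-(1-2\bar\sigma)V+2\eta\bar\sigma\rho.$$

For $\bar\sigma=\frac12$ this is a contradiction. Hence $\sigma\le\frac12$ and $\rho\ge(1-m)V/2$. We now get a contradiction for $\bar\sigma=\frac12-\frac\eta5$ too, because $\bar\sigma(1-m)\ge2/5$. Also $\sigma F=\rho-F'/2\ge0$. This proves (6).

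### Step 3. The eigenfunction

Fix $\mu\in[0,\mu_*]$ and $\alpha\ge1$ with

$$\alpha(\alpha+2\eta)\le2(1+\mu)(2-\alpha). \tag{7}$$

The function $\psi=wV^{\alpha/2}$ satisfies $L\psi=-\tilde\lambda\psi$, where

$$\tilde\lambda=\frac qm\Big[\frac\alpha2\Big(\frac\alpha2+\eta\Big)F+\Big(1-\frac\alpha2\Big)V+\frac\alpha2m\Big].$$

By (6) and (7), $\tilde\lambda$ is nonincreasing. The Wronskian $r\psi^2(\varphi/\psi)_r$ vanishes at $0$ and at infinity, and its derivative has the sign of $\lambda-\tilde\lambda$. It is therefore nonpositive. Thus $g^2/V^\alpha$ is nonincreasing, and

$$\lambda\le\tilde\lambda(0)=q+q(1-\alpha/2)/\mu_*.$$

Let $G=V^\alpha/\langle V^\alpha\rangle$. The function $g^2-G$ has mean zero and can change sign only from $+$ to $-$, while $g^2+G$ decreases. Their product has nonnegative mean, so

$$R\ge\langle V^{2\alpha}\rangle/\langle V^\alpha\rangle^2. \tag{8}$$

Integration by parts gives

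$$2=\langle-g^2r\partial_r\log(g^2V^s)\rangle\ge(s+\alpha)\langle g^2z\rangle.$$

The virial identity $\int|\nabla\varphi|^2=\frac p2\int zw^q\varphi^2$ gives $(1+\lambda)\langle w^{-q}g^2\rangle=p(1-\frac12\langle g^2z\rangle)$. Inserting these bounds in (2) yields

$$\Gamma\ge\frac\alpha{s+\alpha}-\eta+\frac{s\mu}2\cdot\frac{1-1/(s+\alpha)}{\mu+(1-\alpha/2)q/p}. \tag{9}$$

### Step 4. A lower bound for $R$

Define

$$c=\tfrac12(1+5\eta-\mu),\qquad b=\tfrac12(1+7\eta-5\mu),\qquad K=\tfrac\eta2(1+\eta+\mu)-\mu(1+\mu).$$

By (6), $b>0$ and $K\ge0$. Choose $d\ge0$ with

$$d(b+d)\ge K, \tag{10}$$

and put $c_-=\frac12+\frac{11}5\eta$ and $c_+=c+d$.

Let $\delta=(\frac12(1+\mu-\eta)-\sigma)_+$. Then $c_-\le s-\sigma\le c+\delta$, with equality on the right where $\delta>0$. At such points $0\le\eta+2\sigma=1+\mu-2\delta$, so

$$V-(\eta+2\sigma)(V-m)\ge\mu(1-V)+2\delta\Big(V-\frac\mu{1+\mu}\Big)\ge0.$$

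Since $F\le(1-V)/(1+\mu)$, equation (5) gives, almost everywhere,

$$\delta'\le K-\Big(\eta-2\mu+\frac{2V}{1-V}\Big)\delta.$$

In the variable $x$, the mean $\langle\cdot\rangle$ has density $\varpi\propto e^{-sx}/\rho$, and $\varpi'=-(s-\sigma)\varpi$. For the bounded functions $\psi\ge0$ with $\psi(0)=0$ used below, integration by parts gives

$$\langle\psi'\rangle=\langle(s-\sigma)\psi\rangle,\qquad \Big\langle\delta\Big[(b+\delta)\psi+\frac{2V\psi}{1-V}-\psi'\Big]\Big\rangle\le K\langle\psi\rangle. \tag{11}$$

Take $\psi=Y$ and $\psi=Y^2$, where $Y=1-V^\alpha$. In both cases $\psi'\le2V\psi/(1-V)$, because $\alpha\ge1$. Jensen's inequality and (10) then give $\langle\delta\psi\rangle\le d\langle\psi\rangle$. Hence $c_-\langle\psi\rangle\le\langle\psi'\rangle\le c_+\langle\psi\rangle$. As $Y'=\alpha(1-Y)$, this gives

$$t:=\frac{\langle Y\rangle}{1-\langle Y\rangle}\in\Big[\frac\alpha{c_+},\frac\alpha{c_-}\Big],\qquad \langle Y^2\rangle\ge\frac{2\alpha\langle Y\rangle}{2\alpha+c_+}.$$

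By (8),

$$R-1\ge\frac{t(2\alpha-c_+t)}{2\alpha+c_+}\ge\frac{\alpha^2(2c_--c_+)}{c_-^2(2\alpha+c_+)}. \tag{12}$$

### Step 5. A lower bound for $\mu_*$

Let $5\le p\le5.5$ and $\mu\le\min(0.04,\mu_*)$, so that $b\ge1$. For $\psi=1-V$ the square bracket in (11) is at least $1$. Therefore

$$\langle\delta\rangle\le K\langle1-V\rangle\le K/(1+c_-)\le0.503K,$$

and $\varpi(0)=\langle s-\sigma\rangle\le c+0.503K$.

Changing variables gives $C_0=4\pi\eta\,w(0)^2(1+\mu_*)/\varpi(0)$. Also

$$\frac2{p+1}(C_0/s)^{q/2}=J(w)\le J\big((1+r^2)^{-1}\big)=p(2\pi/3)^{q/2}.$$

Together these give

$$1+\frac1{\mu_*}\le\frac{p(p+1)}2\Big(\frac{A}{1+\mu_*}\Big)^{q/2},\qquad A=\frac{p+1}6(c+0.503K). \tag{13}$$

For fixed $\mu$, $A$ is convex in $p$, so it is bounded by its endpoint values. The function $(1+t)^{1+q/2}/t$ decreases for $0<t<2/q$.

With $\mu=0$ we have $A\le1.218$ on $[5,5.5]$. If $\mu_*\le0.04$, then (13) would give

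$$26\le17.875\,(1.218/1.04)^{2.25}<25.6.$$

So we may take $\mu=0.04$, and then $A\le1.167$ on $[5,5.1]$. If $\mu_*\le0.055$ there, then (13) would give

$$19.18\le15.555\,(1.167/1.055)^{2.05}<19.14.$$

Thus $\mu_*>0.04$ for $p\in[5,5.5]$, and $\mu_*>0.055$ for $p\in[5,5.1]$.

### Step 6. Conclusion

Choose $\mu,\alpha,d$ as in the table. The remaining columns are evaluated at the left endpoint of each range, with $K,b,c_\pm$ rounded.

| $p$ | $\mu$ | $\alpha$ | $d$ | $K$ | $b$ | $c_-$ | $c_+$ | $R\ge$ | $\Gamma\ge$ |
|---|---|---|---|---|---|---|---|---|---|
| $[5,5.1]$ | .055 | 1.128 | .080 | .10510 | 1.23750 | 1.05000 | 1.17750 | 1.3100 | .2410 |
| $[5.1,5.5]$ | .040 | 1.126 | .086 | .11497 | 1.25366 | 1.03659 | 1.17576 | 1.3089 | .2315 |
| $[5.5,\infty)$ | 0 | 1.120 | .100 | .13580 | 1.27778 | .98889 | 1.15556 | 1.3106 | .2145 |

Throughout the first two ranges, the last fraction in (9) is at least $0.61/0.406>3/2$. The last column uses the resulting bound $\Gamma\ge\frac\alpha{s+\alpha}-\eta+\frac34s\mu$.

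Conditions (7) and (10) hold at each left endpoint, and they persist as $\eta$ decreases. For (10), note that $d(b+d)-K$ is concave in $\eta$ and positive at $\eta=0$.

The bound on $\Gamma$ improves as $\eta$ decreases. So does (12), because $c_-$ and $c_+-c_-$ both decrease while $c_-\ge2(c_+-c_-)$. Hence the left side of (3) exceeds $0.004$, $0.002$ and $0.03$ on the three ranges respectively. ∎

## 3. The orbits around the center

Let $S^1=\mathbb R/2\pi\mathbb Z$ and $\mathcal C=\{y\in\mathbb R^2:y_2>0\}\times S^1$, with measure $dy\,d\theta/2\pi$. Operators on $\mathcal C$ carry the Neumann condition. Let $\mathcal S$ be the space of smooth functions whose derivatives of all orders $\ge0$ are $O(e^{-\tau|y|})$ for every $\tau<1$.

**Proposition 3.** *For $T$ in some open interval there are positive solutions $U_T\in\mathcal S$ of*

$$-\Delta_yU-T^{-2}U_{\theta\theta}+U=U^p,$$

*radial in $y$, even in $\theta$ and smooth in $T$, with the following properties.*

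1. *$U_T$ attains its maximum only at $(0,0)$, and $U_T\ge c_\tau e^{-\tau|y|}$ for each $\tau>1$.*
2. *The function*
$$W(T)=T\int_{\mathcal C}\Big(\tfrac12|\nabla_yU_T|^2+\tfrac1{2T^2}(\partial_\theta U_T)^2+\tfrac12U_T^2-\tfrac1{p+1}U_T^{p+1}\Big)$$
*satisfies $W'>0$ and $W''>0$.*
3. *The operator $L_T(t)=-\Delta_y-T^{-2}(\partial_\theta+it)^2+1-pU_T^q$ on $\mathcal C$ is invertible for $0<|t|\le\frac12$. The kernel of $L_T:=L_T(0)$ is spanned by $\partial_\theta U_T$ and $\partial_{y_1}U_T$.*

*Proof.* The map $u\mapsto u_+^p$ is $C^4$ from $H^2$ to $L^2$. As in [Da], apply the Crandall–Rabinowitz theorem at $U=w$, $T^{-2}=\lambda$, among functions radial in $y$ and even in $\theta$. We obtain a $C^3$ branch of positive solutions

$$U=w+a\varphi\cos\theta+\tfrac14a^2\big(L^{-1}h+(L+4\lambda)^{-1}h\,\cos2\theta\big)+O(a^3).$$

Projecting the terms of order $a^2$ and $a^3$ on $\varphi\cos\theta$ gives $T^{-2}=\lambda+\beta a^2+O(a^3)$, with $\beta$ as in (1). By Proposition 2, $dT/da<0$ for small $a>0$. We restrict to a small interval of such $a$.

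By elliptic regularity, $U\to w$ and $a^{-1}U_\theta\to-\varphi\sin\theta$ in $C^2$ as $a\to0$. This gives the assertion about the maximum.

As $a\to0$, $W'$ tends to the energy of $w$ on the half-plane, which is positive. Moreover $W-TW'=T^{-1}\int U_\theta^2$ has positive $a$-derivative for small $a>0$. That derivative equals $-TW''\,dT/da$, so $W''>0$.

At $a=0$, the operator $L_T(t)$ is invertible for $0<|t|\le\frac12$. Its kernel at $t=0$ is spanned by $\partial_1w$ and $\varphi e^{\pm i\theta}$. So only small $t$ need be considered.

Split by parity in $y_1$ and take Schur complements onto this kernel. The two determinants are holomorphic in $t$, and at $a=0$ they equal $\lambda t^2$ and $\lambda^2t^2(t^2-4)$. By Rouché's theorem, each has exactly two zeros near $0$ for small $a$, counted with multiplicity. One zero is $t=0$, because of $\partial_{y_1}U$ and $\partial_\theta U$ respectively. By complex conjugation, nonzero real zeros come in pairs $\pm t$. Hence there are none.

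An additional kernel element at $t=0$ could be taken even in $y_1$ and $\theta$ and close to $\varphi\cos\theta$. It would be orthogonal to $L_T\partial_aU=(\partial_aT^{-2})U_{\theta\theta}$. This is impossible, since $\partial_aT^{-2}\ne0$ and $U_{\theta\theta}=-a\varphi\cos\theta+O(a^2)$.

Comparison with $e^{-\tau|y|}$ and Schauder estimates give the lower bound in 1 and $U\in\mathcal S$. They also show that $u\in H^2$ and $L_Tu\in\mathcal S$ imply $u\in\mathcal S$. By the lower bound,

$$U^{p-j}u_1\cdots u_j\in\mathcal S\qquad\text{whenever }u_1,\dots,u_j\in\mathcal S. \tag{14}$$

Since $L_T$ is invertible on the symmetric functions, smoothness in $T$ follows by repeatedly differentiating the equation and using (14). ∎

Fix $T_*$ in this interval.

## 4. A stable set of closed geodesics

Let $M$ be a component of $\partial\Omega$; it is a closed orientable surface. Loops are smooth maps $S^1\to M$. Fix $0<\rho_0<\frac12\operatorname{inj}(M)$. We define a length $\ell\ge\operatorname{inj}(M)$.

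If $M$ is not a sphere, $\ell$ is the infimum of the lengths of noncontractible embedded loops.

If $M$ is a sphere, a *sweepout* is a path of embedded loops whose end loops have length at most $\rho_0$, and which gives a map $S^2\to M$ of nonzero degree when the end loops are coned off by short geodesics. Let $\ell$ be the infimum over sweepouts of the maximal length. If all loops of a path were shorter than $\operatorname{inj}(M)$, coning them all off would show that the degree is zero. So $\ell\ge\operatorname{inj}(M)$.

We use Grayson's curve shortening flow [Gr] in the form proved in [DMMS, Theorem 1.2].

> There is a continuous, length nonincreasing semiflow on embedded loops with the following property. Given $\ell>2\rho_0$ and $\tau>0$, there is $\delta>0$ such that any compact set of embedded loops shorter than $\ell+\delta$ is carried in finite time to loops that either are shorter than $\ell-\delta$, or have length within $\tau^2$ of $\ell$ and geodesic curvature less than $\tau$ in absolute value.

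Let $\mathcal K$ be the set of simple closed geodesics of length $\ell$, parametrized with constant speed. On an orientable surface, a closed geodesic that is a $C^1$ limit of embedded loops is simple. Hence $\mathcal K$ is compact. For small $\tau$, loops of the second kind above are $C^1$-close to $\mathcal K$ once parametrized with constant speed. The definition of $\ell$ then shows that $\mathcal K\neq\emptyset$.

After dilating $\Omega$, we may assume that $\ell=2\pi T_*$. For $\kappa$ near $1$ and $\gamma$ $C^1$-close to $\mathcal K$, put

$$\mathcal A_\kappa(\gamma)=\kappa\int_{S^1}W(|\gamma'|/\kappa)\,ds,\qquad c_0=2\pi W(T_*).$$

The critical points of $\mathcal A_\kappa$ are constant speed geodesics. By Jensen's inequality, $\mathcal A_1(\gamma)<c_0$ implies that $\gamma$ is shorter than $\ell$.

Let $\mathbb V\subset L^2(S^1,\mathbb R^3)$ be the space of trigonometric polynomials of degree at most $d$, and let $\Pi$ be the orthogonal projection onto it. For $\xi\in\mathbb V$ set

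$$\mathcal A_{\kappa,\xi}(\gamma)=\mathcal A_\kappa(\gamma)+\tfrac\Lambda2|\Pi\gamma-\xi|^2.$$

Since $W',W''>0$, the Hessian of $\mathcal A_1$ at $\gamma\in\mathcal K$ is at least $c\|Y\|_{H^1}^2-C\|Y\|_{L^2}^2$. Also $\|Y-\Pi Y\|_{L^2}\le d^{-1}\|Y\|_{H^1}$. Fix $d$ and $\Lambda$ so large that the Hessian of $\mathcal A_{1,\Pi\gamma}$ at $\gamma$ is uniformly $H^1$-coercive for $\gamma\in\mathcal K$.

The geodesic equation and interpolation give $\|\gamma_1-\gamma_2\|_{H^1}\le C\|\gamma_1-\gamma_2\|_{L^2}$ on $\mathcal K$. So we may also assume that $\Pi$ is injective on $\mathcal K$.

The implicit function theorem and compactness now give critical points $\gamma(\kappa,\xi)$ of $\mathcal A_{\kappa,\xi}$ for $(\kappa,\xi)$ near $\{1\}\times\Pi\mathcal K$. They are smooth in all variables, and $\gamma(1,\Pi\gamma_*)=\gamma_*$ for $\gamma_*\in\mathcal K$. Put

$$f(\xi)=\mathcal A_{1,\xi}(\gamma(1,\xi)),\qquad\text{so that}\qquad\nabla f(\xi)=\Lambda(\xi-\Pi\gamma(1,\xi)).$$

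The critical set of $f$ at level $c_0$ is exactly $\Pi\mathcal K$.

**Lemma 4.** *Let $\mathcal O$ be any sufficiently small neighborhood of $\Pi\mathcal K$. If $f_n\to f$ in $C^1(\mathcal O)$, then $f_n$ has a critical point in $\mathcal O$ for all large $n$.*

*Proof.* Suppose that this fails along a subsequence. Choose $\rho>0$ so that $\mathcal O$ contains the $3\rho$-neighborhood of $\Pi\mathcal K$. There are $\mu,\delta_0>0$ with $5\delta_0<\mu\rho$ such that

$$|\nabla f|\ge2\mu\quad\text{where }\rho\le\operatorname{dist}(\cdot,\Pi\mathcal K)\le2\rho\text{ and }|f-c_0|\le2\delta_0.$$

Let $\mathcal O_1=\{\operatorname{dist}(\cdot,\Pi\mathcal K)<\rho,\ f<c_0+\delta_0\}$. Starting in $\mathcal O_1$, follow a unit speed pseudo-gradient flow along which $f_n$ decreases at rate at least $|\nabla f_n|/2$. Stop as soon as $f_n\le c_0-\delta_0$.

For large $n$, no trajectory crosses the shell above, since that would lower $f_n$ by at least $\mu\rho/2$. As $f_n$ has no critical point, every trajectory stops in finite time. We obtain a deformation of $\mathcal O_1$ inside $\mathcal O$ into $\{f<c_0\}$, during which $f$ increases by at most $2\|f_n-f\|_\infty$.

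Now let $\gamma$ lie in a small $C^1$-neighborhood $\mathcal U$ of $\mathcal K$, and let $\xi=\Pi\gamma\in\mathcal O_1$. Join $\gamma$ to $\gamma(1,\xi)$ by pointwise geodesic interpolation. By coercivity, $\mathcal A_{1,\xi}$ is convex along this path, and it is stationary at $\gamma(1,\xi)$. Hence $\mathcal A_1\le\mathcal A_1(\gamma)$ along the path, and $f(\xi)\le\mathcal A_1(\gamma)$.

Follow this by the image under $\gamma(1,\cdot)$ of the deformation above. This deforms $\mathcal U$, through embedded loops, into $\{\mathcal A_1<c_0\}$. By taking $n$ large, the increase of $\mathcal A_1$ along the way is made as small as we wish.

If $M$ is not a sphere, curve shortening provides a noncontractible loop in $\mathcal U$. Deforming it contradicts the definition of $\ell$.

If $M$ is a sphere, curve shortening provides $\delta\in(0,\ell-\rho_0)$ and a sweepout by constant speed loops in which all loops of length at least $\ell-\delta$ lie in $\mathcal U$. The loops of length at least $\ell$ lie on finitely many subpaths in $\mathcal U$ whose end loops have length $\ell-\delta$. Replace each subpath by its deformed image, joined to the old end loops by their deformation tracks. For large $n$ these tracks stay in $\{\mathcal A_1<c_0\}$. The result is a homotopic sweepout of maximal length less than $\ell$, a contradiction. ∎

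## 5. The reduction

Write $\varepsilon=\kappa/k$, with $k$ a large integer and $\kappa$ near $1$. On $\Omega$ we use

$$(u,v)=\varepsilon^{-2}\int_\Omega uv,\qquad\|u\|=(u,u)^{1/2},\qquad\|u\|_*=\sum_{j\le2}\varepsilon^j\|\nabla^ju\|.$$

For $H^2$ functions satisfying the Neumann condition, rescaling gives

$$\|u\|_*\le C(\|\varepsilon^2\Delta u\|+\|u\|),\qquad\|u\|_\infty\le C\varepsilon^{-1/2}\|u\|_*. \tag{15}$$

On this space, $S(u)=-\varepsilon^2\Delta u+u-u_+^p$ is the $(\cdot,\cdot)$-gradient of

$$I(u)=\varepsilon^{-2}\int_\Omega\Big(\tfrac{\varepsilon^2}2|\nabla u|^2+\tfrac12u^2-\tfrac1{p+1}u_+^{p+1}\Big).$$

Estimates below are uniform over loops near $\mathcal K$ in a $C^\infty$-bounded set.

### 5.1. Profiles

Let $n$ be a unit normal to $\gamma$ in $M$, and let $\nu$ be the inner normal of $\Omega$. We use coordinates $(s,y)$ defined by

$$x=x'+\varepsilon y_2\nu(x'),\qquad x'=\exp_{\gamma(s)}(\varepsilon y_1n(s)).$$

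The Neumann condition becomes $\partial_{y_2}u=0$ at $y_2=0$.

Let $\chi(y)$ be a fixed radial cutoff, dilated so that it equals $1$ for $|y|\le20|\log\varepsilon|$ and $0$ for $|y|\ge40|\log\varepsilon|$. An exponentially decaying *profile* $\mathcal F(s,y,\theta)$ is identified with the function $\chi(y)\mathcal F(s,y,ks)$ on $\Omega$. On profiles, $\varepsilon\partial_s$ acts as $\kappa\partial_\theta+\varepsilon\partial_s$. Put $T=|\gamma'(s)|/\kappa$ and $U=U_T$.

For a tangent field $Y=Y^\parallel\gamma'/|\gamma'|+Y^\perp n$, let

$$D_Y=-T^{-1}Y^\parallel\partial_\theta-Y^\perp\partial_{y_1},\qquad Z[Y]=D_YU\in\ker L_T.$$

For $X\in\mathbb R^3$, define $Z^*[X]\in\ker L_T$ by requiring $|\gamma'|\int_{\mathcal C}Z^*[X]Z[Y]=X\cdot Y$ for all tangent $Y$.

Integration by parts shows that replacing $\mathcal G(s,ks)$ by its $\theta$-average changes its integral by $O(\varepsilon\int\sup_\theta|\partial_s\mathcal G|\,ds)$. In particular,

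$$(Z^*[X],Z[Y])=\int X\cdot Y\,ds+O(\varepsilon)\big(\|X\|_{H^1}\|Y\|_{L^2}+\|X\|_{L^2}\|Y\|_{H^1}\big). \tag{16}$$

Let a dot denote the derivative at fixed $x\in\Omega$ when $\gamma$ varies in the direction $Y$. Differentiating the coordinates gives $\dot y_2=0$ and

$$(\dot s,\varepsilon\dot y_1)=-(Y^\parallel/|\gamma'|,Y^\perp)+O\big(\varepsilon|y|(|Y|+|Y'|)\big).$$

So if $\mathcal F$ depends smoothly on the derivatives of $\gamma$ at $s$ up to order $j\ge1$, then

$$\|\varepsilon\dot{\mathcal F}-D_Y\mathcal F\|\le C\varepsilon\|Y\|_{H^j}. \tag{17}$$

### 5.2. Approximate solutions

**Lemma 5.** *There are profiles $U_1,\dots,U_4$ in $\mathcal S$ satisfying the Neumann condition, and tangent fields $E_0,\dots,E_3$, such that*

$$v_\gamma=U+\sum_{j=1}^4\varepsilon^jU_j,\qquad E(\gamma)=\sum_{j=0}^3\varepsilon^jE_j$$

*satisfy*

$$S(v_\gamma)=\varepsilon Z^*[E(\gamma)]+\varepsilon^5R_5+\varepsilon^6R_6. \tag{18}$$

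*The terms $U_j$, $E_{j-1}$ and $R_j$ are smooth functions of the derivatives of $\gamma$ at $s$ up to order $j+1$. The $R_j$ and their derivatives are $O(e^{-|y|/2})$, uniformly in $\varepsilon$. Moreover $I(v_\gamma)=\mathcal A_\kappa(\gamma)+O(\varepsilon)$, and $E_0$ is the $L^2$-gradient $\nabla\mathcal A_\kappa(\gamma)$.*

*Proof.* In the coordinates $(s,\varepsilon y)$, the metric is a smooth function of $\varepsilon y,\gamma,\gamma',\gamma''$. At $y=0$ it is diagonal with entries $|\gamma'|^2,1,1$. Expand $S(v_\gamma)$ in powers of $\varepsilon$. The term of order zero vanishes. At order $j$ we need

$$L_TU_j=H_j+Z^*[E_{j-1}],$$

where $H_j$ is determined by the earlier terms and lies in $\mathcal S$ by (14). Choose $E_{j-1}$ so that the right side is orthogonal to $\ker L_T$, and solve with $U_j\perp\ker L_T$. Each slow derivative $\partial_s$ comes with a factor $\varepsilon$, which gives the count of derivatives.

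On the support of $\chi$ we have $|U_j|/U\le Ce^{|y|/100}\le C\varepsilon^{-2/5}$. Thus Taylor's formula applies to the nonlinearity and gives the remainders. The errors due to $\chi$ are $O(\varepsilon^8e^{-|y|/2})$.

Writing $I(v_\gamma)$ in the coordinates $(s,y)$ and averaging gives $\mathcal A_\kappa(\gamma)+O(\varepsilon)$. Differentiating in these coordinates before averaging shows that its derivative in a fixed smooth direction $Y$ is $d\mathcal A_\kappa[Y]+O(\varepsilon)$. By (16)–(18), the same derivative is

$$(S(v_\gamma),\dot v_\gamma)=\int E_0\cdot Y\,ds+O(\varepsilon).$$

Letting $k\to\infty$ identifies $E_0$. ∎

Let $P$ denote pointwise projection onto $TM$. The Hessian of $\mathcal A_{\kappa,\xi}$ at $\gamma(\kappa,\xi)$ is invertible on smooth fields. We can therefore choose $Y_1,Y_2,Y_3$ successively, smooth in $(\kappa,\xi,s)$, so that

$$\gamma_\varepsilon=\exp_{\gamma(\kappa,\xi)}(\varepsilon Y_1+\varepsilon^2Y_2+\varepsilon^3Y_3)$$

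satisfies $E(\gamma_\varepsilon)+\Lambda P(\Pi\gamma_\varepsilon-\xi)=O(\varepsilon^4)$.

From now on all profiles refer to $\gamma_\varepsilon$, and $v=v_{\gamma_\varepsilon}$. Define $B:\mathbb V\to L^2(\Omega)$ by $BX=Z^*[X]$, with adjoint $B^*$. Put

$$r(u,\xi)=\Pi\gamma_\varepsilon-\xi+\varepsilon B^*(u-v),\qquad\mathcal I(u,\xi)=I(u)+\tfrac\Lambda2|r(u,\xi)|^2.$$

The $u$-gradient of $\mathcal I$ is $S(u)+\Lambda\varepsilon Br$. At $u=v$ it has norm $O(\varepsilon^5)$, and its linearization is the self-adjoint operator

$$\mathcal L=S'(v)+\Lambda\varepsilon^2BB^*.$$

### 5.3. Absence of resonance

**Lemma 6.** *For $(\kappa,\xi)$ in a neighborhood of $\{1\}\times\Pi\mathcal K$ and all large $k$, every Neumann function $\phi\in H^2(\Omega)$ satisfies $\|\phi\|_*\le C\varepsilon^{-2}\|\mathcal L\phi\|$.*

*Proof.* Otherwise, by (15), there is a sequence along which $k\to\infty$, $\kappa\to1$, $\xi\to\Pi\gamma_*$ with $\gamma_*\in\mathcal K$, and

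$$\|\phi\|=1,\qquad\|\mathcal L\phi\|=o(\varepsilon^2).$$

Along this sequence $\gamma_\varepsilon\to\gamma_*$ and $E=E(\gamma_\varepsilon)\to0$ smoothly.

*Step 1: $\phi$ is a slowly modulated translation.* We have $\|S'(v)\phi\|\to0$ and $\|\phi\|_*\le C$. The $y$-derivatives of $\chi$ tend to zero, so $S'(v)(\chi\phi)$ and $S'(v)((1-\chi)\phi)$ tend to zero in norm. Since $v\to0$ on the support of $1-\chi$, we get $\|(1-\chi)\phi\|\to0$.

On the support of $\chi$, the coefficients of $S'(v)$ in the variables $(y,\theta=ks)$ converge uniformly to those of $L_{T_*}$. Sort the Fourier series in $s$ by residues modulo $k$:

$$\chi\phi=\sum_{-k/2<j\le k/2}e^{ijs}\phi_j(y,ks),$$

where the $\phi_j$ are functions on $\mathcal C$. By Parseval's identity, $\sum\|\phi_j\|_{L^2}^2\asymp1$ and $\sum\|L_{T_*}(j/k)\phi_j\|^2_{L^2}\to0$.

Fix a small $\delta>0$. By Proposition 3, the terms with $|j|>\delta k$ contribute $o(1)$. For $|j|\le\delta k$,

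$$\operatorname{dist}(\phi_j,\ker L_{T_*})\le C\|L_{T_*}(j/k)\phi_j\|_{L^2}+C\delta\|\phi_j\|_{L^2}.$$

Letting $\delta\to0$ slowly, we find real tangent fields $X$ whose components are trigonometric polynomials of degree $o(k)$, such that

$$\|\phi-Z[X]\|\to0,\qquad\|X\|_{L^2}\asymp1,\qquad\varepsilon^j\|X\|_{H^j}\to0\quad(j\ge1). \tag{19}$$

*Step 2: a test function.* The operator $\mathcal H=\nabla^2\mathcal A_\kappa(\gamma_\varepsilon)+\Lambda P\Pi$ is elliptic and uniformly coercive. Let $Y=\mathcal H^{-1}X$. Then

$$\|Y\|_{H^2}\le C,\qquad\varepsilon^j\|Y\|_{H^{j+2}}\to0\quad(j\ge1). \tag{20}$$

Differentiate (18) in the direction $Y$ and multiply by $\varepsilon$. The resulting terms are as follows.

- The variation of the fast variables $(y_1,\theta)$ gives $\varepsilon D_YZ^*[E]$.
- The variation of $E_0$ gives $\varepsilon^2Z^*[\nabla^2\mathcal A_\kappa Y]$.
- The variation of $E_j$, $j\ge1$, contributes $O(\varepsilon^{j+2}\|Y\|_{H^{j+2}})$.
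- The other variations of the coordinates, the frame and $Z^*$ contribute $O(\varepsilon^2\|E\|_{C^1}\|Y\|_{H^1})$.
- By (17), the remainder $R_j$ contributes $O(\varepsilon^j+\varepsilon^{j+1}\|Y\|_{H^{j+1}})$.

By (20), the last three are $o(\varepsilon^2)$. Hence, in norm,

$$S'(v)(\varepsilon\dot v)=\varepsilon D_YZ^*[E]+\varepsilon^2Z^*[\nabla^2\mathcal A_\kappa Y]+o(\varepsilon^2).$$

The profile $D_YZ^*[E]$ is even under $(y_1,\theta)\mapsto(-y_1,-\theta)$, whereas $\ker L_T$ is odd. So we can solve $L_T\Psi=D_YZ^*[E]$ for each $s$, with $\Psi$ bilinear in $Y(s)$ and $E(s)$. Then $\|\Psi\|\to0$ and

$$\|S'(v)\Psi-D_YZ^*[E]\|\le C\varepsilon\|E\|_{C^2}\|Y\|_{H^2}=o(\varepsilon).$$

The function $\Theta=\varepsilon\dot v-\varepsilon\Psi$ satisfies the Neumann condition. By (16) and (17), $\Theta=Z[Y]+o(1)$ and $B^*\Theta=\Pi Y+o(1)$. Therefore

$$\mathcal L\Theta=\varepsilon^2Z^*[\mathcal HY]+o(\varepsilon^2)=\varepsilon^2Z^*[X]+o(\varepsilon^2).$$

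By (16) and (19),

$$o(\varepsilon^2)=(\mathcal L\phi,\Theta)=(\phi,\mathcal L\Theta)=\varepsilon^2\big(\|X\|_{L^2}^2+o(1)\big),$$

a contradiction. ∎

## 6. Proof of Theorem 1

Let $\xi$ range over a small neighborhood $\mathcal O$ of $\Pi\mathcal K$, and let $\kappa=k\varepsilon$ be close to $1$. By Lemma 6, $\mathcal L$ is invertible. For $u=v+\phi$, the equation $\nabla_u\mathcal I=0$ reads

$$\phi=\mathcal L^{-1}\big[-\nabla_u\mathcal I(v,\xi)+(v+\phi)_+^p-v^p-pv^q\phi\big].$$

By (15), the right side maps a ball $\|\phi\|_*\le C\varepsilon^3$ into itself, with Lipschitz constant $O(\varepsilon^{-2}\varepsilon^{5/2})$. We obtain a solution $u(\xi)$ with $\|u-v\|_\infty=O(\varepsilon^{5/2})$. It is $C^1$ in $\xi$ by the implicit function theorem.

Set $f_{\varepsilon,k}(\xi)=\mathcal I(u(\xi),\xi)$. Then $\nabla f_{\varepsilon,k}=\Lambda(\partial_\xi r)^{\mathsf T}r$, where $\partial_\xi r$ is taken at fixed $u$. By (16) and (17),

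$$\partial_\xi r=\Pi\partial_\xi\gamma_\varepsilon-\mathrm{Id}-B^*(\varepsilon\partial_\xi v)+(\varepsilon\partial_\xi B)^*\phi=-\mathrm{Id}+O(\varepsilon). \tag{21}$$

So $r=0$ at a critical point of $f_{\varepsilon,k}$, and there $S(u)=0$. By elliptic regularity and the maximum principle, $u$ is a positive classical solution of (P). It is nonconstant, since it is $O(\varepsilon^{5/2})$ outside an $O(\varepsilon|\log\varepsilon|)$-neighborhood of $\gamma_\varepsilon$ and of order one on $\gamma_\varepsilon$. Also, $r=0$ gives $\nabla\mathcal A_\kappa(\gamma_\varepsilon)=O(\varepsilon)$, so $\gamma_\varepsilon$ has geodesic curvature $O(\varepsilon)$.

By Lemma 5 and (21), $f_{\varepsilon,k}\to f$ in $C^1(\mathcal O)$ whenever $\varepsilon\to0$ and $k\varepsilon\to1$. Lemma 4 therefore gives $\varepsilon_0,c>0$ such that $f_{\varepsilon,k}$ has a critical point for **all** pairs with

$$0<\varepsilon<\varepsilon_0,\qquad|k\varepsilon-1|<c.$$

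For each small $\varepsilon$ there are at least $c/\varepsilon$ such integers $k$.

It remains to show that different $k$ give different solutions. Choose levels

$$\max_yU_{T_*}(y,\pi)<t_1<t_2<U_{T_*}(0,0),$$

with $t_2$ so close to the maximum that $\{U_{T_*}\ge t_2\}$ lies in a small half-ball about $(0,0)$ on whose closure $U_{T_*}>t_1$. If $\mathcal O$, $c$ and $\varepsilon_0$ are small, then $u$ is uniformly close to $\chi(y)U_{T_*}(y,ks)$. Exactly $k$ components of $\{u>t_1\}$ then meet $\{u>t_2\}$. Hence $u$ determines $k$, and the solutions are distinct and uniformly bounded. ∎
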